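\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\jj}{\mathsf j}
\newcommand{\cc}{\mathsf c}
\newcommand{\xx}{\mathsf x}
\newcommand{\sss}{\mathsf s}
\newcommand{\hh}{\mathfrak h}
\newcommand{\hp}{\mathfrak h^{\mathrm{per}}}
\newcommand{\Lp}{\mathcal L^{\mathrm{per}}}
\newcommand{\Lk}{\mathcal L^{\mathrm{kpz}}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\osc}{\operatorname{osc}}

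\begin{document}

\title[Discrete time periodic TASEP in the full parameter range]{Relaxation time limit of discrete time periodic TASEP in the full parameter range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the totally asymmetric simple exclusion process with parallel updates on a ring, and let the size $L$, the number of particles $N$ and the hopping probability $p$ all vary. For general initial conditions we prove that the height function converges to the periodic KPZ fixed point, locally uniformly in space and time, whenever
$\min\{N,\,L-N,\,|L-2N|+L\sqrt{1-p}\}\to\infty$.
This condition is necessary, whatever normalization is used. On every longer time scale the limit is a Brownian motion. As a corollary we prove the small-period conjecture of Baik, Liao and Liu. The main tool is a general theorem: a last passage model with i.i.d.\ weights that converges to the directed landscape on the plane also converges on the cylinder, and the limit does not depend on the model.
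\end{abstract}
\maketitle

\section{Introduction}

On the line, the large-time limit of models in the Kardar--Parisi--Zhang (KPZ) class is described by the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}. On a ring of size $L$, the correlation length $t^{2/3}$ reaches the size of the system when $t$ is of order $L^{3/2}$. This is the relaxation time scale, and a different limit appears there. For the continuous time totally asymmetric simple exclusion process (TASEP), the one-point distributions of this limit were found in \cite{Pro,BL18} and the multi-point distributions in \cite{BL19,BL21}.

Liao \cite[Theorem 2.4]{Liao} obtained the same multi-point limit for discrete time TASEP with parallel updates. In that theorem $p$ is fixed, the density $N/L$ stays in a compact subset of $(0,1)$, and the times are distinct. The initial condition must satisfy three analytic assumptions, which are verified for the step initial condition and, when $N$ divides $L$, for the flat one.

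Two recent papers go further in continuous time. Baik, Liao and Liu \cite{BLL} computed the multi-point limit of TASEP for all upper semicontinuous initial profiles, with the density bounded away from $0$ and $1$. They named the limit the periodic KPZ fixed point, and announced that their analysis adapts to discrete time. Aggarwal, Corwin and Schmid \cite{ACS} constructed the periodic directed landscape and proved convergence of periodic exponential last passage percolation and periodic ASEP, with $N$ of order $L$.

In this paper we determine exactly when the discrete time model has this limit. The answer depends on the single parameter
\[
\Lambda\asymp\min\{N,\ L-N,\ |L-2N|+L\sqrt{1-p}\},
\]
defined in \eqref{eq:par}. Our results are the following.
\begin{enumerate}
\item If $\Lambda\to\infty$, the height function converges to the periodic KPZ fixed point, locally uniformly in space and time, for general initial conditions. For example, $N$ may grow arbitrarily slowly compared to $L$, and at half filling it suffices that $L^2(1-p)\to\infty$.
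\item If $\Lambda\not\to\infty$, no choice of initial conditions, times, centering and scaling gives this limit.
\item If $\Lambda\to\infty$, then on every time scale longer than the relaxation scale the height function converges to a Brownian motion. This implies \cite[Conjecture 1.6(b)]{BLL}, whose one-point case was proved in \cite{BLS,BLL}.
\end{enumerate}
Results (1) and (3) pass to continuous time TASEP under the sole condition $\min\{N,L-N\}\to\infty$, so they extend the known range there too. We do not treat times shorter than the relaxation scale, and we obtain no rate of convergence.

The proofs do not use the Bethe ansatz. Periodic formulas from \cite{BLL,BLS} enter only to identify the limiting distributions and two constants. We start from the planar results of Dauvergne, Nica and Vir\'ag \cite{DNV,DV}, which cover all parameters, and strengthen them to locally uniform convergence using the log-concavity found in \cite{BKM}.

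The idea of assembling the cylinder from short time steps that look planar is due to \cite{ACS}. There, planar landscapes are glued along overlaps, and model-specific control of geodesics is used. We replace the gluing by an inclusion--exclusion inequality on a cycle (Lemma~\ref{lem:cycle}), and exchange the time steps one at a time in the manner of Lindeberg; see \cite{DZ} for an exchange argument in the planar setting. As a result, planar convergence is the only input needed.

\subsection*{Outline of the paper}
Section~\ref{sec:results} contains the main results. In Section~\ref{sec:lpp} we reduce the relaxation time limit to two statements on last passage percolation, which are proved in Sections~\ref{sec:plane} and~\ref{sec:cyl}. Section~\ref{sec:long} treats longer times. Section~\ref{sec:nec} shows that the condition $\Lambda\to\infty$ is necessary.

\section{Models and main results}\label{sec:results}

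Let $N<L$ be positive integers and $0<p<1$. Put $M=L-N$, $\rho=N/L$ and $q=1-p$. The process $\mathrm{dpTASEP}(L,N,p)$ consists of particles $x_k(t)\in\Z$, $k\in\Z$, with $x_{k+1}(t)<x_k(t)$ and $x_{k+N}(t)=x_k(t)-L$. In each time step, a particle whose right neighboring site is empty at the start of the step moves there with probability $p$. These decisions are independent apart from the periodicity. Initial conditions are deterministic.

Define
\begin{equation}\label{eq:par}
\nu=\sqrt{1-4p\rho(1-\rho)},\quad \jj=\frac{1-\nu}2,\quad \cc=\frac{p(1-2\rho)}\nu,\quad
\Lambda=L\rho(1-\rho)\nu,\quad T=\frac{\nu^3L^2}{pq\sqrt\Lambda}.
\end{equation}
Here $\jj$ is the current in infinite volume, $\cc$ is the characteristic speed and $T$ is the relaxation time. We have $\nu^2=q+p(1-2\rho)^2$, so $\max\{q,(1-2\rho)^2\}\le\nu^2\le q+(1-2\rho)^2$. Treating $\rho\in[\frac14,\frac34]$ and its complement separately gives, with absolute constants,
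\begin{equation}\label{eq:Lam}
\Lambda\asymp\min\{N,\ M,\ |M-N|+L\sqrt q\}.
\end{equation}

\begin{notation}
We consider sequences of models indexed by $n$, and usually omit $n$ from the parameters. As in \cite{Liao}, the superscripts $(L)$ and $(\infty)$ mark periodic and planar objects, and $\mathrm{per}$ and $\mathrm{kpz}$ mark their limits. The symbol $\Rightarrow$ denotes convergence in law for the topology of locally uniform convergence. We write $\R^4_\uparrow=\{(x,s;y,t):s<t\}$ and $\osc=\max-\min$.
\end{notation}

\begin{definition}[Height function]
For integers $t\ge0$ and $a$, set
\[
J(t,a)=\max\{k:x_k(t)\ge a\},\qquad H(t,a)=\frac{\jj t-\rho a-J(t,a)}{\sqrt\Lambda}.
\]
The function $H$ has period $L$ in $a$. For $\gamma\in\R$ and $\tau\ge0$, set $\hh_n(\gamma,\tau)=H(t,\lfloor\cc t+\gamma L\rfloor)$ with $t=\lfloor\tau T\rfloor$.
\end{definition}

Let $\UC$ be the set of $1$-periodic upper semicontinuous functions $f:\R\to[-\infty,\infty)$ with $f\not\equiv-\infty$. We say that $f_n\to f$ in $\UC$ if, for every $\gamma$, we have $\limsup f_n(\gamma_n)\le f(\gamma)$ for all $\gamma_n\to\gamma$, and $f_n(\gamma_n)\to f(\gamma)$ for some $\gamma_n\to\gamma$.

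\subsection{The relaxation time scale}
Below, $\Lp$ is the random continuous function on $\R^4_\uparrow$ given by Theorem~\ref{thm:transfer}, and
\[
\hp(\gamma,\tau;f)=\max_{x\in\R}\{f(x)+\Lp(x,0;\gamma,\tau)\}.
\]

\begin{theorem}[Relaxation time limit]\label{thm:main}
Consider any sequence $\mathrm{dpTASEP}(L_n,N_n,p_n)$ with $\Lambda\to\infty$. If $\hh_n(\cdot,0)\to f$ in $\UC$, then
\[
\hh_n\Rightarrow\hp(\cdot,\cdot\,;f)\qquad\text{on }\R\times(0,\infty).
\]
The convergence is joint for finitely many initial conditions driven by the same waiting times (see Section~\ref{sec:geom}). The limit is the periodic KPZ fixed point: its $m$-point distribution functions are the functions $\mathbb F^{(m)}_f$ of \cite{BLL}.
\end{theorem}

\begin{remark}\label{rem:compact}
The hypothesis on the initial conditions only names the limit. After relabeling the particles we have $\max\hh_n(\cdot,0)\in(-\Lambda^{-1/2},0]$. By compactness of the space of hypographs, every such sequence has a subsequence that converges in $\UC$.
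\end{remark}

\begin{remark}
In the notation of \cite[Theorem 2.4]{Liao} we have $T=c_1L^{3/2}$, $\cc=c_2$, $\jj-\rho\cc=c_3$ and $\sqrt\Lambda=-c_5L^{1/2}$. Take arbitrary $\tau_i>0$ and $\gamma_i,\mathrm x_i\in\R$, and integers
\[
t_i=\tau_iT+O(1),\quad a_i=\cc t_i+\gamma_iL+O(1),\quad k_i=(\jj-\rho\cc)t_i-\rho\gamma_iL-\mathrm x_i\sqrt\Lambda+O(1).
\]
Since $\mathbb F_f^{(m)}$ is continuous \cite[Theorem 1.5]{BLL}, Theorem~\ref{thm:main} gives
\[
\PP\Big(\bigcap_{i=1}^m\{x_{k_i}(t_i)\ge a_i\}\Big)\to\mathbb F^{(m)}_f\big(\mathrm x_1,\dots,\mathrm x_m;(\gamma_i,\tau_i)_{i=1}^m\big).
\]
\end{remark}

\begin{theorem}[Necessity]\label{thm:nec}
Suppose $\liminf\Lambda<\infty$. Let the initial conditions, the times $t_n$, the numbers $a_n\in\R$ and $b_n>0$, and the functions $g_n:\R\to\R$ be arbitrary. Suppose that
\[
Z_n(\gamma)=b_n^{-1}\big(g_n(\gamma)-J(t_n,\lfloor a_n+\gamma L\rfloor)\big)
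\]
converges in finite-dimensional distributions to a continuous process $Z$. Then $Z(\gamma)-Z(0)$ is non-random for every $\gamma$. In particular, $Z$ does not have the law of $\hp(\cdot,\tau;f)$ for any $\tau>0$ and $f\in\UC$.
\end{theorem}

\subsection{Longer time scales}
For longer times we must center with the exact current $\jj_L=\lim_{t\to\infty}\EE J(t,0)/t$ of the finite ring. The stationary measure gives weight proportional to $q^{-k}$ to a configuration with $k$ clusters (see \cite[Section 3.1]{Liao}), and there are $\frac Lk\binom{N-1}{k-1}\binom{M-1}{k-1}$ such configurations. Hence
\[
\jj_L=\frac pL\cdot\frac{\sum_{k\ge1}\binom{N-1}{k-1}\binom{M-1}{k-1}q^{-k}}{\sum_{k\ge1}k^{-1}\binom{N-1}{k-1}\binom{M-1}{k-1}q^{-k}} .
\]
Put $\kappa_n=(\jj_L-\jj)T/\sqrt\Lambda$, and let $\mathbf B$ be a standard Brownian motion.

\begin{theorem}[Super-relaxation limit]\label{thm:long}
If $\Lambda\to\infty$, then $\kappa_n\to1$. Moreover, for every sequence $R_n\to\infty$ and all initial conditions,
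\[
\frac{\hh_n(\gamma,R_n\tau)-\max\hh_n(\cdot,0)+\kappa_nR_n\tau}{\sqrt{R_n}}\ \Rightarrow\ \frac{\pi^{1/4}}{\sqrt2}\,\mathbf B(\tau)\qquad\text{on }\R\times(0,\infty).
\]
\end{theorem}

\begin{corollary}[Small-period limit]\label{cor:BLL}
Let $R_n\to\infty$, and let $f_n\in\UC$ satisfy $\max f_n=o(\sqrt{R_n})$. Then
\[
\frac{\hp(\gamma,R_n\tau;f_n)+R_n\tau}{\sqrt{R_n}}\ \Rightarrow\ \frac{\pi^{1/4}}{\sqrt2}\,\mathbf B(\tau)\qquad\text{on }\R\times(0,\infty).
\]
\end{corollary}

By periodicity the convergence is uniform in $\gamma$. Rescaling to period $R_n^{-2/3}$ gives \cite[Conjecture 1.6(b)]{BLL}.

\begin{remark}[Continuous time]
For fixed $L,N$ and $p\to0$, the model with time multiplied by $p$ converges to continuous time TASEP. One jump, or a shift by one site, changes $H$ by at most $\Lambda^{-1/2}$. Since $p_n$ may tend to $0$ arbitrarily fast, the limits in Theorems~\ref{thm:main} and~\ref{thm:long} also hold in continuous time whenever $\min\{N,M\}\to\infty$. There $\Lambda=L\rho(1-\rho)$, $T=L^2/\sqrt\Lambda$, $\jj=\rho(1-\rho)$, $\cc=1-2\rho$ and $\jj_L=NM/(L(L-1))$.
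\end{remark}

\section{Last passage percolation and proof of Theorem~\ref{thm:main}}\label{sec:lpp}

\subsection{A general convergence theorem}

\begin{definition}[Last passage model]
A last passage model consists of a law on $\R$, a linear form $\ell_0$ on $\R^2$, positive integers $M,N$, and a linear bijection $u\mapsto(\xx(u),\sss(u))$ of $\R^2$. We require that $\sss(e_1),\sss(e_2)>0$ and that $(M,-N)$ is mapped to $(1,0)$. Lattice points are identified with their images. The \emph{mesh} is the larger of the lengths of the images of $e_1$ and $e_2$.

In the \emph{planar environment}, the variables $\xi_v$, $v\in\Z^2$, are i.i.d.\ with the given law. In the \emph{periodic environment}, $\xi_{v+(M,-N)}=\xi_v$ and the variables are otherwise i.i.d. An up-right path $(\pi_0,\dots,\pi_k)$ has weight $\sum_{i=1}^k\xi_{\pi_i}-\ell_0(\pi_k-\pi_0)$. The maximal weight of a path from $u$ to $v$ is denoted by $d^{(\infty)}(u;v)$ in the planar environment and by $d^{(L)}(u;v)$ in the periodic one. It is $-\infty$ if there is no path. We extend both functions to real points by rounding the lattice coordinates down.
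\end{definition}

Both functions satisfy $d(u;w)\ge d(u;v)+d(v;w)$. For a pair $(u;v)$ we write $\Delta x=\xx(v)-\xx(u)$ and $\Delta s=\sss(v)-\sss(u)$. Let $\mathcal L$ be the directed landscape of \cite{DOV}, and put $\Lk(x,s;y,t)=\mathcal L(x/2,s;y/2,t)$.

\begin{theorem}[From the plane to the cylinder]\label{thm:transfer}
There is a random continuous function $\Lp$ on $\R^4_\uparrow$ with the following property. For every sequence of last passage models with mesh tending to $0$ and $d_n^{(\infty)}\Rightarrow\Lk$, we have $d_n^{(L)}\Rightarrow\Lp$. Moreover, for every $A>0$ the random variables
\begin{equation}\label{eq:Cn}
C_n(A)=\sup\big\{d_n^{(L)}(u;v)+|\Delta x|:\ u,v\in\Z^2,\ |\sss(u)|,|\sss(v)|\le A\big\}
\end{equation}
are tight as $n\to\infty$.
\end{theorem}

The law of $\Lp$ inherits translation invariance from the lattice. Taking exponential weights and comparing with \cite[Theorem C]{ACS} shows that $\max_{k\in\Z}\Lp(x,s;y+k,t)$ is the periodic directed landscape, up to the normalization of coordinates. We do not use this fact.

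\subsection{Geometric weights}\label{sec:geom}
Let $\PP(\omega_v=k)=pq^k$ for $k\ge0$. For $u=(i,k)$ put
\begin{equation}\label{eq:coord}
\ell(u)=\rho i+(1-\rho)k,\qquad \sss(u)=\frac{\ell(u)}{\jj T},\qquad \xx(u)=\frac{i-k-\cc T\sss(u)}L .
\end{equation}
Together with $\xi_v=\jj(1+\omega_v)/\sqrt\Lambda$ and $\ell_0=\ell/\sqrt\Lambda$, this defines a last passage model.

\begin{proposition}\label{prop:plane}
If $\Lambda\to\infty$, then the mesh of this model tends to $0$ and $d_n^{(\infty)}\Rightarrow\Lk$.
\end{proposition}

We recall the standard link with the particles. Let $\mathcal T(i,k)$ be the first time at which $x_k\ge i-k$. It vanishes outside the set $U=\{(i,k):k>J(0,i-k)\}$, and $U$ is closed under adding $e_1$ and $e_2$. A jump that has become possible stays possible until it is made. So we may realize the process through
\begin{equation}\label{eq:rec}
\mathcal T(v)=\max\{\mathcal T(v-e_1),\mathcal T(v-e_2)\}+1+\omega_v,\qquad v\in U,
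\end{equation}
with periodic waiting times $\omega$. The same $\omega$ can be used for all initial conditions.

\subsection{Proof of Theorem~\ref{thm:main}}
It suffices to argue along subsequences. By Theorem~\ref{thm:transfer}, Proposition~\ref{prop:plane} and the Skorokhod representation, we may assume that almost surely $d_n:=d_n^{(L)}\to\Lp$ locally uniformly and $\limsup_nC_n(A)<\infty$ for every $A$. Then $\Lp$ also satisfies the bound in \eqref{eq:Cn}, so the maximum defining $\hp$ is attained. The rest of the convergence proof is deterministic, which gives the joint statement as well.

Let $u=(a+k,k)$, let $t\ge0$, and put $h=(\jj t-\rho a-k)/\sqrt\Lambda$. From \eqref{eq:coord} and the identity $\jj(1-\jj)=p\rho(1-\rho)$ we get
\begin{equation}\label{eq:shift}
\sss(u)=\frac tT-\frac{(1-\jj)q}{\nu^2L}\,h,\qquad \xx(u)=\frac{a-\cc t}L+\frac{(1-\jj)(1-2\rho)}{\sqrt\Lambda}\,h .
\end{equation}
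The two coefficients of $h$ are at most $L^{-1}$ and $\Lambda^{-1/2}$ in absolute value.

Put $u_a=(a+J(0,a),J(0,a))$. This corresponds to $t=0$ and $h=H(0,a)$ in \eqref{eq:shift}. Now $\max H(0,\cdot)$ is bounded and $\osc H(0,\cdot)\le L\rho(1-\rho)/\sqrt\Lambda$. Therefore $\max_a|\sss(u_a)|\to0$.

A point outside $U$ that has a successor in $U$ is one of the $u_a$. Also $u_a+(1,1)\in U$. Hence by \eqref{eq:rec}, the function $\Phi_n(v)=(\jj\mathcal T(v)-\ell(v))/\sqrt\Lambda$ satisfies, for $v\in U$,
\begin{equation}\label{eq:sand}
\max_a\{H(0,a)+d_n(u_a+(1,1);v)\}-\Lambda^{-1/2}\le\Phi_n(v)\le\max_a\{H(0,a)+d_n(u_a;v)\}.
\end{equation}

Let $v_n$ be lattice points converging to $(\gamma,\tau)$ with $\tau>0$. They lie in $U$ for large $n$. Choose a maximizer $x$ for $\hp(\gamma,\tau;f)$, and integers $a_n$ with $a_n/L\to x$ and $H(0,a_n)\to f(x)$. By \eqref{eq:shift} we have $u_{a_n}\to(x,0)$, so $\liminf\Phi_n(v_n)\ge\hp(\gamma,\tau;f)$.

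Next let $a_n$ attain the right-hand maximum in \eqref{eq:sand}. By the lower bound just proved and by \eqref{eq:Cn}, both $H(0,a_n)$ and $\xx(u_{a_n})$ are bounded. Along subsequences, then, $a_n/L\to x$ and $u_{a_n}\to(x,0)$ for some $x$. This gives $\limsup\Phi_n(v_n)\le\hp(\gamma,\tau;f)$. Thus $\Phi_n(v_n)\to\hp(\gamma,\tau;f)$.

Now let $(\gamma_n,\tau_n)\to(\gamma,\tau)$, $t=\lfloor\tau_nT\rfloor$ and $a=\lfloor\cc t+\gamma_nL\rfloor$. Given $y\in\R$, choose integers $k_n$ such that $h_n=(\jj t-\rho a-k_n)/\sqrt\Lambda\to y$. Then $v_n=(a+k_n,k_n)\to(\gamma,\tau)$ by \eqref{eq:shift}, and
\[
H(t,a)\le h_n\iff x_{k_n}(t)\ge a\iff\mathcal T(v_n)\le t\iff\Phi_n(v_n)\le h_n .
\]
Since $y$ is arbitrary, $\hh_n(\gamma_n,\tau_n)\to\hp(\gamma,\tau;f)$. As this holds along all convergent sequences, the convergence is locally uniform and the limit is continuous.

It remains to identify the limit. First, every $f\in\UC$ is a limit of initial conditions with $N=L/2$. Indeed, the Lipschitz functions $\varphi(\gamma)=\max_x\{f(x)-\lambda|x-\gamma|\}$ converge to $f$ in $\UC$ as $\lambda\to\infty$. Each of them is approximated by $J(0,a)=\lfloor-a/2-\sqrt\Lambda\,\varphi(a/L)\rfloor$, which is an admissible profile for large $L$.

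For fixed $L=2N$ and $p\to0$, the variables $\hh_n(\gamma_i,\tau_i)$ converge jointly in law to the rescaled heights of continuous time TASEP. By \cite[Theorem 1.4]{BLL}, the joint distribution function of the latter tends to $\mathbb F^{(m)}_f$ as $L\to\infty$. Applying what we have proved to a sequence $p_n\to0$ that decays fast enough completes the proof. \qed

\section{Convergence on the plane}\label{sec:plane}

In this section we prove Proposition~\ref{prop:plane}, and write $d=d^{(\infty)}$. Put $\alpha=1-\jj/\rho$ and $\beta=1-\jj/(1-\rho)$. The identity $\jj(1-\jj)=p\rho(1-\rho)$ gives $\alpha,\beta\in(0,1)$, $\alpha\beta=q$ and $\rho\alpha+(1-\rho)\beta=\nu$. Set
\[
\mu_1=(1-\jj)\rho^2\alpha,\qquad\mu_2=(1-\jj)(1-\rho)^2\beta,\qquad\theta=(1-\rho)\beta/\nu,
\]
all of which lie in $(0,1)$. We have
\[
\jj T=\frac{\nu\Lambda^{3/2}}{(1-\jj)q\rho(1-\rho)},\qquad \jj-\rho\cc=\frac{\jj\rho\alpha}{(1-\rho)\nu},\qquad \jj+(1-\rho)\cc=\frac{\jj(1-\rho)\beta}{\rho\nu}.
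\]
So in the variables $X=\mu_1i$ and $Y=\mu_2k$, the coordinates \eqref{eq:coord} become
\begin{equation}\label{eq:XY}
\sss=\frac{\theta X+(1-\theta)Y}{\Lambda^{3/2}},\qquad\xx=\frac{X-Y}{(1-\jj)\Lambda}.
\end{equation}
A lattice step therefore changes $\sss$ by at most $\Lambda^{-3/2}$ and $\xx$ by at most $2/\Lambda$.

\subsection{Convergence at fixed times}
Let $G(u,v)$ be the maximal sum of the $\omega$'s along an up-right path from $u$ to $v$, endpoints included. Let $g(i,k)=(q(i+k)+2\sqrt{qik})/p$.

\begin{theorem}[{\cite[Theorem 13.1]{DV}, building on \cite[Theorem 1.1]{DNV}}]\label{thm:DV}
Let $p_n\in(0,1)$ and $z_n=(i_n,k_n)$ be such that $i_n$, $k_n$ and $i_nk_nq_n/p_n$ tend to infinity. Let $g'$ and $g''$ be the derivatives of $g$ in its first variable at $z_n$, and put
\[
\chi^3=\frac{(g'(1+g'))^2}{-2g''},\qquad\varsigma=\frac{2\chi^2}{g'(1+g')} .
\]
Let $u$ and $v$ be the lattice roundings of $sz_n+x\varsigma e_1$ and $tz_n+y\varsigma e_1$. Then $\chi^{-1}(G(u,v)-\nabla g(z_n)\cdot(v-u))$ converges in law to $\mathcal L(x,s;y,t)$, jointly for finitely many pairs $s<t$ and locally uniformly in $x,y$.
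\end{theorem}

We take $z_n=\Lambda^{3/2}(\mu_1^{-1},\mu_2^{-1})$. The hypotheses hold because $\mu_1,\mu_2\le1$ and $\mu_1\mu_2\le q$. At this point
\[
\nabla g+(1,1)=\frac{(\rho,1-\rho)}\jj,\qquad g'(1+g')=\frac{\mu_1}{(1-\jj)\jj^2},\qquad -g''=\frac{\mu_1^2}{2\jj(1-\jj)^2\Lambda^{3/2}} .
\]
Hence $\chi=\sqrt\Lambda/\jj$ and $\varsigma=2(1-\jj)\Lambda/\mu_1$, and
\[
d(u;v)=\chi^{-1}\big(G(u,v)-\omega_u-\nabla g\cdot(v-u)\big).
\]
Here $\EE\omega_u/\chi\le\Lambda^{-1/2}$. By \eqref{eq:XY}, the point $sz_n+x\varsigma e_1$ has coordinates $(2x,s+o(1))$. We conclude:
\begin{equation}\label{eq:fdd}
\parbox{0.86\textwidth}{there are lattice points $[w]_n\to w$, $w\in\R^2$, such that $d([u]_n;[v]_n)$ converges to $\Lk(u;v)$ in finite-dimensional distributions.}
\end{equation}
To make this uniform, we must rule out exceptional points near which passage times are unusually small.

\subsection{A uniform lower tail}
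The following lemma and its proof are from \cite{BKM}. We include the argument for rectangles.

\begin{lemma}\label{lem:lc}
The function $F(y)=\PP(G(u,v)\le y)$ is log-concave on $\Z$.
\end{lemma}

\begin{proof}
Let the rectangle have $m\times k$ sites with $m\ge k$. By \cite[Proposition 1.3]{Joh}, $F(y)$ is proportional to the sum of
\[
w(h)=\prod_{i<j}(h_i-h_j)^2\prod_i\binom{h_i+m-k}{h_i}q^{h_i}
\]
over integers $y+k-1\ge h_1>\dots>h_k\ge0$.

Given two decreasing vectors $h,h'$, let $h^-$ and $h^+$ be their average rounded down and up in each coordinate. The numbers $h_i^--h_j^-$ and $h_i^+-h_j^+$ differ by at most $1$, and have the same sum as $h_i-h_j$ and $h_i'-h_j'$. The one-variable factors in $w$ are log-concave. Therefore $w(h)w(h')\le w(h^-)w(h^+)$.

The discrete Pr\'ekopa--Leindler inequality \cite{KL,HKS} states that if nonnegative functions on $\Z^k$ satisfy $\phi_1(h)\phi_2(h')\le\phi_3(h^-)\phi_4(h^+)$, then $\sum\phi_1\sum\phi_2\le\sum\phi_3\sum\phi_4$. Apply it to the restrictions of $w$ that define $F(y-1)$, $F(y+1)$, $F(y)$ and $F(y)$.
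\end{proof}

\begin{lemma}\label{lem:tail}
There are absolute constants $c,\Lambda_0>0$ with the following property. Let $\Lambda\ge\Lambda_0$ and $\Lambda^{-5/4}\le\delta\le1$. If $u,v$ are lattice points with $\delta/4\le\Delta s\le4\delta$ and $|\Delta x|\le4\delta^{2/3}$, then
\[
\PP\big(d(u;v)<-y\delta^{1/3}\big)\le c^{-1}e^{-cy}\qquad\text{for all }y\ge0 .
\]
\end{lemma}

\begin{proof}
We may take $u=0$. Let $X,Y$ be the coordinates of $v$, and put $\Lambda'=Y^{2/3}$ and $\chi'=\sqrt{\Lambda'}/\jj$. Since $\Lambda\delta^{2/3}\ge\Lambda^{1/6}$ is large, \eqref{eq:XY} gives $\Lambda'\asymp\Lambda\delta^{2/3}$ and $X-Y=O(\Lambda')$. In particular $\chi'\asymp\chi\delta^{1/3}$ and $\chi'\ge1$.

Apply Theorem~\ref{thm:DV} with $\Lambda'$ in place of $\Lambda$ in the definition of $z_n$. It shows that $\Gamma=(G(e_1,v)-\nabla g\cdot v)/\chi'$ is tight along every admissible sequence of parameters with $\Lambda\to\infty$. So there are $A,\Lambda_0$ such that $\PP(|\Gamma|\le A)\ge3/4$ whenever $\Lambda\ge\Lambda_0$.

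The distribution function $F$ of $G(e_1,v)$ thus satisfies $F(y_-)\le1/4$ and $F(y_+)\ge3/4$ for two integers $y_-<y_+$ within $(A+2)\chi'$ of $\nabla g\cdot v$. By Lemma~\ref{lem:lc}, $F(y_--i(y_+-y_-))\le3^{-i}$ for all $i\ge0$. The claim follows because $d(0;v)\ge\chi'\Gamma/\chi$.
\end{proof}

\begin{lemma}\label{lem:holes}
Let $\mathcal B\subset\R^2$ be bounded. With probability tending to $1$ as $n\to\infty$ and then $\delta\to0$, we have $d(u;v)\ge-\delta^{1/4}$ for all lattice points $u,v\in\mathcal B$ with $\delta\le\Delta s\le3\delta$ and $|\Delta x|\le\delta^{2/3}$.
\end{lemma}

\begin{proof}
Put $\delta_k=8^{-k}\delta$, and let $K$ be the last index with $\delta_K\ge\Lambda^{-5/4}$. For $u=(x,s)$, let $u_k^+$ and $u_k^-$ be the lattice roundings of
\[
\big(\delta_k^{2/3}\lfloor x\delta_k^{-2/3}\rfloor,\ \delta_k(\lfloor s/\delta_k\rfloor+2)\big)\quad\text{and}\quad\big(\delta_k^{2/3}\lfloor x\delta_k^{-2/3}\rfloor,\ \delta_k(\lfloor s/\delta_k\rfloor-1)\big).
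\]
For $k\le K$ the rounding errors are $o(\delta_k^{2/3})$ in space and $o(\delta_k)$ in time. We join $u$ to $v$ by the chain
\[
u\to u_K^+\to\dots\to u_1^+\to v_1^-\to\dots\to v_K^-\to v .
\]

\emph{Inner links.} Lemma~\ref{lem:tail} applies at scale $\delta_k$ to the links between levels $k+1$ and $k$, and at scale $\delta_0$ to the middle link. As $u,v$ vary, there are $O(\delta_k^{-5/3})$ links at scale $\delta_k$. So each inner link at scale $\delta_k$ has passage time at least $-\delta_k^{3/10}$, except on an event of probability
\[
O\Big(\sum_{k\ge0}\delta_k^{-5/3}\exp(-c\delta_k^{-1/30})\Big).
\]
This tends to $0$ with $\delta$.

\emph{End links.} The number of possible $u$ need not be polynomial in $\Lambda$, so we argue row by row. Put $R=\Lambda^{1/4}$. By \eqref{eq:XY}, the increments of $X$ and $Y$ from $u$ to $u_K^+$ lie in $[0,17R]$. Follow the row of $u$ to the column of $u_K^+$, and then go up.

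A horizontal step has weight $(\jj(1+\omega)-\rho)/\sqrt\Lambda$, and
\[
\EE[\jj(1+\omega)-\rho]=-\frac{\mu_1}{(1-\jj)^2}\ge-4\mu_1,\qquad\EE(\jj\omega)^2\le\frac{2\mu_1\mu_2}{(1-\jj)^4}\le32\mu_1\mu_2 .
\]
For a nonnegative variable $\zeta$ and $\lambda\ge0$ we have $\EE e^{-\lambda(\zeta-\EE\zeta)}\le e^{\lambda^2\EE\zeta^2/2}$. Fix $u_K^+$ and a row, and sum the weights backwards from the column of $u_K^+$ over at most $17R/\mu_1$ steps. By Doob's inequality, all these sums are at least $-69R/\sqrt\Lambda$, except with probability $e^{-cR/\mu_2}$.

There are at most $1+17R/\mu_2$ rows to consider, and $(1+17R/\mu_2)e^{-cR/\mu_2}=O(e^{-cR/2})$ because $\mu_2\le1$. The column is handled in the same way, with $\mu_1$ and $\mu_2$ exchanged. There are $O(\Lambda^3)$ possible points $u_K^+$. Hence, with probability tending to $1$, we have $d(u;u_K^+)\ge-138\Lambda^{-1/4}$ for all $u$. The links $v_K^-\to v$ are symmetric.

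Summing along the chain gives $d(u;v)\ge-O(\delta^{3/10})-O(\Lambda^{-1/4})$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
Fix a compact set $\mathcal K\subset\R^4_\uparrow$ and a small $\delta$. Choose a finite set of points such that every endpoint $u$ of a pair in $\mathcal K$ has neighbors $u^\pm$ in this set, within $\delta^{2/3}/2$ in space and $\delta/2$ in time of $u\pm(0,2\delta)$. On the event of Lemma~\ref{lem:holes}, superadditivity gives
\[
d([u^+]_n;[v^-]_n)-2\delta^{1/4}\le d(u;v)\le d([u^-]_n;[v^+]_n)+2\delta^{1/4}
\]
for all $(u;v)\in\mathcal K$. The two bounds involve finitely many passage times, which converge jointly by \eqref{eq:fdd}. Since $\Lk$ is continuous, their limits tend to $\Lk(u;v)$ uniformly on $\mathcal K$ as $\delta\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:transfer}}\label{sec:cyl}

We first prove tightness and derive three properties of every subsequential limit. We then show that these properties determine the law. Throughout, $A$ is a fixed large number, and all paths lie in $\{|\sss|\le A\}$. We take $\delta$ small, put $r=\delta^{1/3}$, and take $n$ large in terms of $\delta$.

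\subsection{Good environments}
Call a planar environment \emph{good} if all lattice points $u,v\in[-3,3]\times[-A,A]$ satisfy
\begin{align}
d^{(\infty)}(u;v)&\le1-\frac{(\Delta x)^2}{20\delta}&&\text{when }0\le\Delta s\le3\delta,\label{eq:G1}\\
d^{(\infty)}(u;v)&\ge-1-\frac{(\Delta x)^2}{2\delta}&&\text{when }\delta/2\le\Delta s\le3\delta.\label{eq:G2}
\end{align}

\begin{lemma}\label{lem:good}
For small $\delta$ we have $\limsup_n\PP(\text{not good})\le\delta^5$.
\end{lemma}

\begin{proof}
By \cite[Corollary 10.7]{DOV}, the supremum of $(\Delta s)^{-1/4}|\Lk(u;v)+(\Delta x)^2/(4\Delta s)|$ over any bounded subset of $\R^4_\uparrow$ has all moments finite. So, except on an event of limiting probability at most $\delta^5$,
\[
\Big|d^{(\infty)}_n(u;v)+\frac{(\Delta x)^2}{4\Delta s}\Big|\le\frac14
\]
for all pairs in a slightly larger box with $\delta/4\le\Delta s\le5\delta$. This gives \eqref{eq:G2}.

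For \eqref{eq:G1}, let $u'$ and $v'$ be the roundings of $u-(0,\delta/2)$ and $v+(0,\delta/2)$. Then
\[
d^{(\infty)}(u;v)\le d^{(\infty)}(u';v')-d^{(\infty)}(u';u)-d^{(\infty)}(v;v')\le\frac34-\frac{(\Delta x)^2}{16\delta}+o(1).\qedhere
\]
\end{proof}

The periodic weights in a strip of width less than $1$ are independent. For $i=0,1,2,3$, extend the weights in $\{i/4\le\xx\le i/4+1/2\}$ to a planar environment by adding independent weights. Call the periodic environment \emph{good} if these four \emph{charts} are good. This fails with limiting probability at most $4\delta^5$.

Every set of width at most $1/4$ has an integer translate inside one of the four strips. So in a good periodic environment, the bound in \eqref{eq:G1} holds for the weight of every path of width at most $1/4$ and duration at most $3\delta$.

We call a path \emph{short} if its duration is at most $3\delta$. Its \emph{range} is its largest horizontal distance from its starting point.

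\begin{lemma}\label{lem:local}
In a good periodic environment the following hold.
\begin{enumerate}
\item[(i)] A short path of range $\varrho$ has weight at most $1-4\delta^{-1/3}\lfloor\varrho/(11r)\rfloor$. If $\varrho\ge10r$, its weight is also at most $1-4\delta^{-1/3}$.
\item[(ii)] Let $|\xx(u)|\le5/2$, $\delta/2\le\Delta s\le3\delta$ and $|\Delta x|\le r$. Suppose that a good planar environment agrees with the periodic one within horizontal distance $10r$ of $u$. Then
$d^{(L)}(u;v)=d^{(\infty)}(u;v)\ge-1-\delta^{-1/3}/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut the path each time its horizontal distance from the previous cut reaches $10r$. Each piece has width at most $22r<1/4$. By \eqref{eq:G1}, each completed piece has weight at most $1-5\delta^{-1/3}\le-4\delta^{-1/3}$, and the final piece has weight at most $1$. There are at least $\lfloor\varrho/(11r)\rfloor$ completed pieces, and at least one if $\varrho\ge10r$.

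(ii) The lower bound on $d^{(\infty)}(u;v)$ is \eqref{eq:G2}. Consider a planar path from $u$ to $v$ of range at least $10r$, and let $w$ be its first vertex at horizontal distance at least $10r$ from $u$. Its weight is at most $d^{(\infty)}(u;w)+d^{(\infty)}(w;v)\le2-5\delta^{-1/3}$, so it is not optimal. By (i), periodic paths of range at least $10r$ also have weight below $-1-\delta^{-1/3}/2$. Paths of smaller range have the same weight in both environments.
\end{proof}

\subsection{Tightness}
Every path splits into at most $2A/\delta+1$ short paths. By Lemma~\ref{lem:local}(i), a short path of range $\varrho$ has weight at most $1+4\delta^{-1/3}-\varrho$. So in a good environment $C_n(A)$ is bounded by a constant that depends only on $A$ and $\delta$. This proves the tightness of \eqref{eq:Cn}.

Let $\mathcal K\subset\R^4_\uparrow$ be compact. For $(u;v)\in\mathcal K$, place lattice points along the segment from $u$ to $v$ with time gaps in $[\delta/2,3\delta]$. For small $\delta$ the horizontal gaps are at most $r$. Applying Lemma~\ref{lem:local}(ii) to each gap, in a suitable chart, shows that $\inf_{\mathcal K}d_n^{(L)}$ is tight.

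\begin{lemma}\label{lem:geo}
With probability tending to $1$ as $n\to\infty$ and then $\delta\to0$, every short subpath of every optimal periodic path with endpoints $(u;v)\in\mathcal K$ has range less than $r/4$.
\end{lemma}

\begin{proof}
Suppose that the environment is good and that a short subpath has range at least $r/4$. Stop it when its range first reaches $r/4$. By \eqref{eq:G1} this part has weight at most $1-\delta^{-1/3}/320$. Hence
\[
\inf_{\mathcal K}d_n^{(L)}\le2C_n(A)+1-\delta^{-1/3}/320 .
\]
Both random variables here are tight and do not depend on $\delta$.
\end{proof}

We now prove equicontinuity. Work in a good environment and on the event of Lemma~\ref{lem:geo}. Let $(u;v),(u';v')\in\mathcal K$ be at distance at most $\eta\ll\delta$. On an optimal path from $u$ to $v$, let $w$ be the first vertex with $\sss(w)\ge\sss(u)+\delta$, and $w'$ the last vertex with $\sss(w')\le\sss(v)-\delta$.

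By Lemma~\ref{lem:local}(ii), $d^{(L)}(u;w)$ and $d^{(L)}(u';w)$ are passage times in one and the same chart. The same holds for $d^{(L)}(w';v)$ and $d^{(L)}(w';v')$. Therefore
\[
d^{(L)}(u';v')\ge d^{(L)}(u';w)+d^{(L)}(w;w')+d^{(L)}(w';v')\ge d^{(L)}(u;v)-2\varpi_n(\eta),
\]
where $\varpi_n$ is the largest modulus of continuity of the four charts on pairs in the box with $\delta/2\le\Delta s\le3\delta$. By planar convergence, $\varpi_n(\eta)\to0$ in probability as $n\to\infty$ and then $\eta\to0$. Exchanging the two pairs gives the reverse inequality. So every subsequence of $d_n^{(L)}$ has a further subsequence converging in law to a continuous function.

\begin{lemma}\label{lem:limit}
Every such limit $\mathcal D$ has the following properties.
\begin{enumerate}
\item[(a)] $\mathcal D(x+1,s;y+1,t)=\mathcal D(x,s;y,t)$, and $\mathcal D$ is superadditive. The functions $\mathcal D(\cdot,s;\cdot,t)$ for disjoint intervals $(s,t)$ are independent.
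\item[(b)] For compact $\mathcal K$, the following holds with probability tending to $1$ as $\delta\to0$. For each $(x,s;y,t)\in\mathcal K$ and each partition $s=s_0<\dots<s_k=t$, there are $z_0=x,z_1,\dots,z_k=y$ such that
\[
\mathcal D(x,s;y,t)=\sum_{i=1}^k\mathcal D(z_{i-1},s_{i-1};z_i,s_i),
\]
and $|z_i-z_{i-1}|\le r/4$ whenever $s_i-s_{i-1}\le\delta$.
\item[(c)] Let $I_1,\dots,I_k\subset[-1,2]$ be closed intervals whose $11r$-neighborhoods project injectively onto disjoint arcs of $\R/\Z$. For $|s|\le A-1$, restrict $\mathcal D(x,s;y,s+\delta)$ to each of the sets $\{x\in I_l,\ |y-x|\le r/2\}$. The joint law of these $k$ functions is within total variation distance $(k+4)\delta^5$ of the law of $k$ independent copies of $\Lk(x,0;y,\delta)$, restricted to the same sets.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) These properties hold before the limit. For intervals with a common endpoint, shrink them slightly and use continuity.

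(b) Use a Skorokhod coupling. With probability close to $1$, there are infinitely many $n$ for which the event of Lemma~\ref{lem:geo} holds, and $C_n(A)$ and $-\inf_{\mathcal K}d^{(L)}_n$ are below a fixed constant. For these $n$, record where an optimal path first reaches each time $s_i$. These positions are bounded by \eqref{eq:Cn}. Take a convergent subsequence of them.

(c) For each $l$, extend the periodic weights in the $11r$-neighborhood of $I_l$ to a planar environment by adding independent weights. These $k$ environments are independent. Except on an event of limiting probability at most $(k+4)\delta^5$, all of them and the periodic environment are good. Then Lemma~\ref{lem:local}(ii) identifies the periodic passage times with the planar ones. Finally, total variation distance is lower semicontinuous under weak convergence.
\end{proof}

\subsection{Uniqueness}
Property (c) describes one time step on every proper arc of the circle. This need not determine its law on the whole circle. The next lemma shows that it nearly determines the probabilities we need.

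\begin{lemma}\label{lem:cycle}
Let $(\mathcal A_l)$ and $(\mathcal A'_l)$, $l\in\Z/4m\Z$, be two families of events. Assume the following.
\begin{enumerate}
\item[(1)] $|\PP(\bigcap_{l\in I}\mathcal A_l)-\PP(\bigcap_{l\in I}\mathcal A'_l)|\le\epsilon$ for every proper subset $I$ of the indices.
\item[(2)] There are numbers $\pi_l$, $l$ even, such that in each family the joint law of the indicators with even index is within total variation distance $\epsilon$ of that of independent $\mathrm{Bernoulli}(\pi_l)$ variables.
\end{enumerate}
Then $|\PP(\bigcap_l\mathcal A_l)-\PP(\bigcap_l\mathcal A'_l)|\le2^{-m}+2^m\epsilon$.
\end{lemma}

\begin{proof}
There are $2m$ even indices. If $m$ of them have $\pi_l\le1/2$, then both probabilities lie in $[0,2^{-m}+\epsilon]$ and we are done.

Otherwise there is a set $I_0$ of $m$ even indices with $\pi_l>1/2$. By inclusion--exclusion,
\[
\PP\Big(\bigcap_{l\in I_0}\mathcal A_l^c\cap\bigcap_{l\notin I_0}\mathcal A_l\Big)=\sum_{I\subset I_0}(-1)^{|I|}\,\PP\Big(\bigcap_{l\in I\cup I_0^c}\mathcal A_l\Big).
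\]
For both families the left side lies in $[0,2^{-m}+\epsilon]$. The term $I=I_0$ is $\pm\PP(\bigcap_l\mathcal A_l)$. Each of the other $2^m-1$ terms is covered by (1).
\end{proof}

Let $\mathcal D$ and $\mathcal D'$ be two subsequential limits, possibly of different sequences of models. Take them independent. Let $\delta$ be a small power of $1/2$. On the set $\{|y-x|\le r/2\}$ define
\[
S_i(x,y)=\mathcal D(x,(i-1)\delta;y,i\delta),
\]
and define $S_i'$ from $\mathcal D'$ in the same way. We claim that for $|i\delta|\le A-2$ and every $[-\infty,\infty]$-valued function $F$ with $F(x+1,y+1)=F(x,y)$,
\begin{equation}\label{eq:onestep}
\big|\PP(S_i\le F\text{ everywhere})-\PP(S'_i\le F\text{ everywhere})\big|\le2\delta^2 .
\end{equation}

Take $m=\lceil2\log_2(1/\delta)\rceil$, and divide the circle into $4m$ equal closed arcs. Their length is much larger than $r$. Let $\mathcal A_l$ be the event that $S_i(x,y)\le F(x,y)$ whenever $x$ lies in the $l$th arc, and define $\mathcal A_l'$ from $S'_i$.

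A proper subfamily of the arcs lies, modulo $1$, in an interval of length $1-1/(4m)$. So Lemma~\ref{lem:limit}(c) with $k=1$ gives hypothesis (1) of Lemma~\ref{lem:cycle}. Applied to the even arcs, it gives hypothesis (2). Both hold with $\epsilon=(2m+10)\delta^5$. Since $2^{-m}\le\delta^2$ and $2^m\le2\delta^{-2}$, the claim \eqref{eq:onestep} follows.

Now fix finitely many pairs $(u_j;v_j)$ with dyadic times in $(-A+2,A-2)$, and real numbers $y_j$. Let $\mathcal D^\delta(u_j;v_j)$ be the maximum of $\sum_iS_i(z_{i-1},z_i)$ over chains from $u_j$ to $v_j$ with time steps $\delta$ and $|z_i-z_{i-1}|\le r/2$. By Lemma~\ref{lem:limit}(a) and (b), it equals $\mathcal D(u_j;v_j)$ with probability tending to $1$ as $\delta\to0$. The same holds for $\mathcal D'$.

Consider the event
\[
\mathcal E=\{\mathcal D^\delta(u_j;v_j)\le y_j\text{ for all }j\}.
\]
Replace the independent functions $S_i$ by the $S_i'$, one at a time. Conditionally on all the functions except the $i$th, the event $\mathcal E$ is either empty or of the form $\{S_i\le F\text{ everywhere}\}$. Here $F(x,y)$ is the infimum of $y_j$ minus the sum of the other steps, taken over all $j$ and all chains whose $i$th step is an integer translate of $(x,y)$.

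By \eqref{eq:onestep}, each replacement changes $\PP(\mathcal E)$ by at most $2\delta^2$. There are at most $2A/\delta$ replacements. Letting $\delta\to0$ shows that $\mathcal D$ and $\mathcal D'$ have the same finite-dimensional distributions at dyadic times. Since $A$ is arbitrary and both are continuous, they have the same law. We call this law $\Lp$, and Theorem~\ref{thm:transfer} is proved. \qed

\section{Asymptotics beyond the relaxation time scale}\label{sec:long}

We show that the height is additive in time up to errors with bounded moments, and then use a classical blocking argument. In this section the constants $C$ do not depend on $n$, which is taken large. Put $T_0=\lceil T\rceil$, and note that $T\ge\Lambda^{3/2}\to\infty$.

\subsection{Comparison with the flat initial condition}
We use a second realization of the dynamics. Let $\eta(t,a)$ be $\mathrm{Bernoulli}(p)$ variables that are $L$-periodic in $a$ and otherwise independent. Set
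\begin{equation}\label{eq:basic}
J(t+1,a)=\min\{J(t,a)+\eta(t,a),\ J(t,a-1),\ J(t,a+1)+1\}.
\end{equation}
This update is monotone in $J$ and commutes with adding constants.

Let $J^s$ be the solution started at time $s$ from $\lfloor-\rho a\rfloor$, and put $H^s(t,a)=(\jj(t-s)-\rho a-J^s(t,a))/\sqrt\Lambda$. Then $0\le H^s(s,\cdot)<1$. So every solution $H$ satisfies, for $t\ge s$ and all $a$,
\begin{equation}\label{eq:comp}
\min H(s,\cdot)-1\le H(t,a)-H^s(t,a)\le\max H(s,\cdot).
\end{equation}
The process $H^s$ is a time shift of a copy of $H^0$, and is independent of the past before time $s$. Define
\[
Q_s=\max_{s\le t\le s+T_0}\max_a|H^s(t,a)|,\qquad\Omega(t)=\osc H^0(t,\cdot).
\]

\begin{lemma}\label{lem:mom}
We have $\|Q_0\|_8\le C$ and $\sup_t\|\Omega(t)\|_4\le C$.
\end{lemma}

\begin{proof}
By \eqref{eq:comp}, $Q_{T_0}\le1+2\max_{T_0\le t\le2T_0}\max_a|H^0(t,a)|$. The right side is tight by Theorem~\ref{thm:main}. So there is $A$ with $\PP(Q_0>A)\le1/2$.

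For $y\ge1$, stop the process when $\max_a|H^0|$ first exceeds $y$. One time step changes $H^0$ by at most $1$. The strong Markov property and \eqref{eq:comp} give
\[
\PP(Q_0>y+A+2)\le\tfrac12\PP(Q_0>y).
\]
This proves the first bound.

By Theorem~\ref{thm:main} and Remark~\ref{rem:compact}, there is $A'\ge1$ such that $\PP(\osc H(T_0,\cdot)\le A')\ge1/2$ for all large $n$ and \emph{all} initial conditions. Let $kT_0\le t\le(k+1)T_0$. Let $k-\Theta$ be the last index $i\le k$ with $\Omega(iT_0)\le A'$. The Markov property gives $\PP(\Theta\ge i)\le2^{-i}$. By \eqref{eq:comp},
\[
\Omega(t)\le A'+\sum_{i=0}^k\mathbf 1_{\Theta\ge i}\,(1+2Q_{(k-i)T_0}).
\]
By H\"older's inequality, the $i$th term has $L^4$ norm at most $C2^{-i/8}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:long}}
Put $W(s,t)=H^s(t,0)$ and $\overline W=W-\EE W$. By \eqref{eq:comp} and Lemma~\ref{lem:mom},
\begin{equation}\label{eq:add}
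\|W(s,t')-W(s,t)-W(t,t')\|_4\le C\qquad\text{for all }s\le t\le t'.
\end{equation}
Thus $\EE W(0,t)$ is additive up to a bounded error. Its slope is $-\kappa_n/T$ by the definition of $\jj_L$. Fekete's lemma then gives
\begin{equation}\label{eq:mean}
|\EE W(0,t)+\kappa_nt/T|\le C\qquad\text{for all }t .
\end{equation}

Fix a positive integer $B$. Put $b=BT_0$ and $W_i=\overline W(ib,(i+1)b)$. The $W_i$ are i.i.d. We claim that
\begin{equation}\label{eq:block}
\Big\|\overline W(0,kb)-\sum_{i=0}^{k-1}W_i\Big\|_4\le C\sqrt k,\qquad\text{with $C$ independent of $B$.}
\end{equation}
To see this, bisect the $k$ blocks repeatedly, as evenly as possible. The $j$th round contributes at most $2^j$ centered errors of the form \eqref{eq:add}. They belong to disjoint time intervals, so they are independent, and their sum has $L^4$ norm at most $C2^{j/2}$. Summing over $2^j<k$ proves \eqref{eq:block}.

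By \eqref{eq:add} and Lemma~\ref{lem:mom}, $\|W(0,t)\|_4\le CB$ for $t\le b$. So by Theorem~\ref{thm:main} and the translation invariance of $\Lp$, the mean and variance of $W(0,b)$ converge to the mean $m_B$ and variance $v_B$ of $\hp(0,B;0)$. By \eqref{eq:mean}, the sequence $\kappa_n$ is bounded, and each limit point $\kappa$ satisfies $|m_B+\kappa B|\le C$ for all $B$. Hence $\kappa_n$ converges to $\kappa=-\lim m_B/B$.

Now put $V_n(\tau)=R_n^{-1/2}\,\overline W(0,\lfloor R_n\tau T\rfloor)$. By \eqref{eq:add} and \eqref{eq:block},
\[
\limsup_n\Big\|V_n(\tau)-R_n^{-1/2}\sum_{i<R_n\tau T/b}W_i\Big\|_4\le C\sqrt{\tau/B}.
\]
By Lyapunov's theorem, the normalized sum converges in finite-dimensional distributions to $\sqrt{v_B/B}\,\mathbf B(\tau)$. So every limit point of a finite-dimensional law of $V_n$ is within Wasserstein distance $O(B^{-1/2})$ of the corresponding law of $\sqrt{v_B/B}\,\mathbf B$. Letting $B\to\infty$ shows that $v_B/B$ has a limit $\sigma^2$, and that $V_n\to\sigma\mathbf B$ in finite-dimensional distributions.

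For tightness, \eqref{eq:add} and \eqref{eq:block} with $B=1$ give
\[
\|\overline W(0,kT_0)-\overline W(0,k'T_0)\|_4\le C|k-k'|^{1/2}.
\]
Kolmogorov's criterion therefore applies to the linear interpolation between multiples of $T_0$. For $kT_0\le t\le(k+1)T_0$ and all $a$, \eqref{eq:comp} gives
\[
|H^0(t,a)-W(0,kT_0)|\le\Omega(kT_0)+1+Q_{kT_0}.
\]
By Lemma~\ref{lem:mom}, the maximum of the right side over $k=O(R_n)$ is $O(R_n^{1/4})$ in probability. Together with \eqref{eq:mean}, this proves the asserted convergence for the flat initial condition, with limit $\sigma\mathbf B$.

For a general initial condition, $\max_a|H(T_0,a)-\max H(0,\cdot)|$ is tight by Theorem~\ref{thm:main} and Remark~\ref{rem:compact}. Applying \eqref{eq:comp} with $s=T_0$ to both $H$ and $H^0$ shows that
\[
\sup_{t\ge T_0}\max_a|H(t,a)-\max H(0,\cdot)-H^0(t,a)|
\]
is tight. So the limit is the same.

Finally we identify the constants. Let $R_n\to\infty$ so slowly that $R_n(\kappa_n-\kappa)\to0$, and that the Prokhorov distance between the flat $\hh_n(0,R_n)$ and $\hp(0,R_n;0)$ tends to $0$. Then $R_n^{-1/2}(\hp(0,R_n;0)+\kappa R_n)$ converges in law to $\mathcal N(0,\sigma^2)$. By \cite{BLS} (see also \cite[Proposition 1.7]{BLL}), $R^{-1/2}(\hp(0,R;0)+R)$ converges in law to $\mathcal N(0,\sqrt\pi/2)$ as $R\to\infty$. Hence $\kappa=1$ and $\sigma^2=\sqrt\pi/2$. \qed

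\begin{proof}[Proof of Corollary~\ref{cor:BLL}]
For each $n$, approximate $f_n$ by initial conditions with $p=\rho=1/2$, as at the end of Section~\ref{sec:lpp}. By Theorems~\ref{thm:main} and~\ref{thm:long}, we can take the $n$th model so large that
\[
\Lambda\ge n,\qquad R_n|\kappa_n-1|\le1,\qquad|\max\hh_n(\cdot,0)-\max f_n|\le1,
\]
and so that in some coupling $|\hh_n-\hp(\cdot,\cdot\,;f_n)|\le1$ on $\R\times[1,nR_n]$ with probability at least $1-1/n$. Now apply Theorem~\ref{thm:long} to this sequence of models.
\end{proof}

\section{Proof of Theorem~\ref{thm:nec}}\label{sec:nec}

By \eqref{eq:Lam}, after passing to a subsequence, either $\min\{N,M\}$ or $|M-N|+L\sqrt q$ is bounded. We first show that for all integers $a=a(n)$ and $a'=a'(n)$,
\begin{equation}\label{eq:rigid}
J(t_n,a)-J(t_n,a')\quad\text{is tight after subtracting deterministic constants.}
\end{equation}
In the first case this is clear, since $\osc_a(J(t,a)+\rho a)\le L\rho(1-\rho)\le\min\{N,M\}$.

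In the second case put $t'=\max\{t_n-L,0\}$. Let $\tilde J$ solve \eqref{eq:basic} from $J(t',\cdot)$ with all $\eta$ equal to $1$. Changing one $\eta$, together with its periodic copies, changes the solution by at most $1$. So $\max_a|J(t_n,a)-\tilde J(t_n,a)|$ has expectation at most $qL^2$, which is bounded.

If $t_n\le L$, then $\tilde J$ is deterministic and \eqref{eq:rigid} follows. If $t_n>L$, put $\Psi(t,a)=2\tilde J(t,a)+a$. It satisfies $\Psi(t+1,a)=1+\min\{\Psi(t,a-1),\Psi(t,a+1)\}$, and therefore
\[
\Psi(t_n,a)=L+\min\{\Psi(t',b):|b-a|\le L,\ b\equiv a+L\bmod2\}.
\]
The function $\Psi(t',\cdot)$ has increments $\pm1$. The function $\Psi(t,a)-(M-N)a/L=2(\tilde J(t,a)+\rho a)$ is $L$-periodic in $a$, and the window in the minimum covers a full period. Hence $\osc_a(\tilde J(t_n,a)+\rho a)=O(|M-N|+1)$. This proves \eqref{eq:rigid}.

Let $Z_n'$ be an independent copy of $Z_n$, and put $D_n(\gamma)=Z_n(\gamma)-Z_n(0)-Z_n'(\gamma)+Z_n'(0)$. Then $D_n$ converges in finite-dimensional distributions to a continuous process $D$ with $D(0)=0$. The variables $b_nD_n(\gamma)$ are integers, and they are tight by \eqref{eq:rigid}.

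Pass to a subsequence along which $b_n\to b\in[0,\infty]$. If $b=\infty$, then $D=0$ because $b_nD_n(\gamma)$ is tight. If $b=0$, then $D=0$ because $D_n(\gamma)$ is tight and lies in $b_n^{-1}\Z$. Otherwise $D$ is continuous with values in $b^{-1}\Z$, so again $D=0$. Thus $Z(\gamma)-Z(0)$ equals an independent copy of itself almost surely, and so it is non-random.

It remains to check that $\hp(\cdot,\tau;f)$ has a random increment. Let $r=\delta^{1/3}$. By \eqref{eq:Cn}, the maximizers defining $\hp(\gamma,\tau;f)$ for $|\gamma|\le1$ lie in a fixed compact set with probability as close to $1$ as we wish. So by Lemma~\ref{lem:limit}(b), with probability tending to $1$ as $\delta\to0$,
\[
\hp(\gamma,\tau;f)=\max_{-r/4\le z\le r/2}\{\hp(z,\tau-\delta;f)+\Lp(z,\tau-\delta;\gamma,\tau)\}\qquad\text{for }\gamma\in\{0,r/4\}.
\]
The two terms in the maximum are independent. By Lemma~\ref{lem:limit}(c) we may replace $\Lp$ by $\Lk$ at a total variation cost of $5\delta^5$.

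The right side then becomes the KPZ fixed point on the line, started from an independent initial profile that is bounded above and supported on a compact interval. By \cite[Theorem 1.2]{SV}, its spatial increments on compact intervals are absolutely continuous with respect to Brownian motion, so they have no atoms. Hence $\hp(r/4,\tau;f)-\hp(0,\tau;f)$ is not constant for small $\delta$. \qed

\end{document}
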